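# The theory of free groups is its own forcing companion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kharlampovich and Sklinos proved that the theories of nonabelian free groups and of non-cyclic torsion-free hyperbolic groups have no model companion. We compute Robinson's substitute, the finite forcing companion, for all of these theories. For free groups it is the theory of free groups itself. For a torsion-free hyperbolic group it is the theory of a canonical hyperbolic group, which is a complete invariant of universal equivalence. We also prove that sufficiently strong small cancellation subgroups of free groups preserve any given formula, for all parameters. This gives an explicit existentially closed group all of whose nontrivial homomorphisms to elementarily free groups are elementary embeddings.

## 1. Introduction

Let $T_{fg}$ be the common theory of nonabelian free groups [KM06, S6]. Its models are called *elementarily free*. For a complete theory $T$ of groups, let $T_\forall$ be its universal part. A model $M$ of $T_\forall$ is *existentially closed* if every finite system of equations and inequations over $M$ that is solvable in a larger model of $T_\forall$ is solvable in $M$. These groups are the analogues of algebraically closed fields. A model companion of $T$ is a first-order axiomatization of them.

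Robinson's finite forcing companion $T^f$ always exists, and equals the model companion when there is one [BR, H]. We use its topological description. The quotients of the free group $F(c_1,c_2,\dots)$ that satisfy $T_\forall$ form a compact metrizable space. Its basic open sets are given by *conditions*: quantifier-free sentences in the $c_i$ consistent with $T$. A property holds for the *generic model* of $T_\forall$ if it holds on a comeager set, and $T^f$ is the set of sentences true in the generic model. It depends only on $T_\forall$.

**Previous results.** Kharlampovich and Sklinos showed that $T_{fg}$ has no model companion [KS1]. They then extended this to all non-cyclic torsion-free hyperbolic groups [KS2]. These theorems say that the existentially closed models do not form an elementary class, but do not determine their theories. Infinitely generated elementarily free groups were studied in [KMS, KN]. Perin proved that elementary subgroups of finitely generated free groups are free factors [Pe]. By work of Bestvina–Feighn and Kharlampovich–Myasnikov, a definable subset of a free group or its complement is negligible: all but finitely many of its elements contain a repeated subword of length proportional to their own [KM13].

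**New results.**

**Theorem A.**

1. For every parameter-free formula $\varphi(\bar x)$ satisfiable in $F_2$ there is a tuple of words $\bar u(p,q)$ such that
$$T_{fg}\vdash \forall p,q\ \big([p,q]\ne1\to\varphi(\bar u(p,q))\big).$$
2. The generic model of the universal theory of free groups is existentially closed and elementarily free. Every embedding of it into an elementarily free group is elementary. In particular, $(T_{fg})^f=T_{fg}$.

So the construction that produces algebraically closed fields from integral domains produces the full theory of free groups from its universal part.

**Theorem B.** To each non-cyclic torsion-free hyperbolic group $\Gamma$ one can associate a torsion-free hyperbolic group $\Gamma^u$, its *universal core*. It is either $F_2$ or a free product of finitely many one-ended retracts of $\Gamma$, and it has the following properties.

1. $\Gamma$ and $\Gamma^u$ have the same universal theory. Two such groups $\Gamma_1,\Gamma_2$ have the same universal theory if and only if $\Gamma_1^u\cong\Gamma_2^u$.
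2. Every nonempty $\emptyset$-definable subset of $(\Gamma^u)^n$ contains a nonempty set defined by a parameter-free existential formula.
3. The generic model of $\mathrm{Th}(\Gamma)_\forall$ is existentially closed, and all its embeddings into models of $\mathrm{Th}(\Gamma^u)$ are elementary. In particular, $\mathrm{Th}(\Gamma)^f=\mathrm{Th}(\Gamma^u)$.

The nonexistence theorems of [KS1, KS2] follow at once (Corollary 6.1).

For the next result, let $w_1,\dots,w_k$, $k\ge2$, be reduced words in a basis of a finitely generated free group $F$. A *piece* is a word with two distinct occurrences in the list $w_1^{\pm1},\dots,w_k^{\pm1}$. Suppose that for some integer $\lambda\geq1$ all pieces have length at most $\lambda$ and all $w_i$ have length at least $N\lambda$. We then call $\langle w_1,\dots,w_k\rangle$ an *$N$-small cancellation subgroup*. For $N\ge3$ it is free on the $w_i$.

**Theorem C.** For every parameter-free formula $\varphi(\bar x)$ there is $N$ with the following property. For every finitely generated free group $F$, every $N$-small cancellation subgroup $H\le F$, and every tuple $\bar h$ in $H$,
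$$H\models\varphi(\bar h)\iff F\models\varphi(\bar h).$$

The constant $N$ does not depend on $\bar h$. Random reduced words of length $n$ have pieces of length $O(\log n)$ with probability tending to $1$. So a random subgroup preserves any prescribed formula, although by Perin's theorem it is not elementary.

Finally, put $[x,y]=xyx^{-1}y^{-1}$ and
$$U_n(p,q)=\prod_{i=1}^{2n}[p^2,q]^{ni}\,p^{(-1)^i},\qquad V_n(p,q)=\prod_{i=2n+1}^{4n}[p^2,q]^{ni}\,p^{(-1)^i}.$$

**Theorem D.** The group
$$G=\big\langle x_n,y_n\ (n\ge20)\ \big|\ x_n=U_n(x_{n+1},y_{n+1}),\ y_n=V_n(x_{n+1},y_{n+1})\big\rangle$$
is locally free, perfect, and has solvable word problem. It is elementarily free, and it is an existentially closed model of the universal theory of free groups. Every nontrivial homomorphism from $G$ to an elementarily free group is an elementary embedding.

By contrast, no group that is existentially closed in the class of all groups has a recursive presentation [LS, IV.8].

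## 2. Quoted results

In this section $\Gamma$ is a non-cyclic torsion-free hyperbolic group. A group $L$ is *fully residually* $P$ if for every finite $S\subseteq L\setminus\{1\}$ some homomorphism $L\to P$ kills no element of $S$. In that case $L$ satisfies the universal theory of $P$, and the converse holds if $L$ is finitely presented. A *$\Gamma$-limit group* is a finitely generated fully residually $\Gamma$ group. A finitely generated torsion-free group is one-ended exactly when it is non-cyclic and freely indecomposable.

**Fact 1** ([S7]; see also [GLS]). The inclusion $\Gamma\le\Gamma*\mathbb Z$ is elementary.

**Fact 2** ([S8]). $\mathrm{Th}(\Gamma)$ is stable.

**Fact 3** ([KM13, PPST]). Every proper subgroup of $\Gamma$ definable with parameters is cyclic.

**Fact 4** ([S7, §1]). There is no infinite sequence of non-injective epimorphisms between $\Gamma$-limit groups. If $L$ is a nonabelian one-ended $\Gamma$-limit group, there are finitely many non-injective epimorphisms $\eta_i:L\to Q_i$ onto $\Gamma$-limit groups with the following property. For each non-injective $f:L\to\Gamma$ there is $\alpha\in\mathrm{Aut}(L)$ such that $f\alpha$ factors through some $\eta_i$.

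**Fact 5** ([RS], [S7, §1]). Let $H\le\Gamma$ be finitely generated and one-ended. There are finitely many embeddings $H\to\Gamma$ up to conjugation in $\Gamma$ and precomposition by the modular group $\mathrm{Mod}(H)\le \mathrm{Aut}(H)$. Unless $H$ is a closed surface group, $\mathrm{Mod}(H)$ preserves the conjugacy class of some nontrivial element.

For the last assertion, take an element of an edge group of the cyclic JSJ decomposition. If $H$ has no cyclic splitting, then $\mathrm{Mod}(H)=\mathrm{Inn}(H)$.

**Fact 6** ([KM13, §2], refining [KM06, S6]). Every definable subset of $F_2^n$ is defined by a Boolean combination of formulas
$$\exists\bar y\,\big(U(\bar x,\bar e,\bar y)=1\ \wedge\ \neg\exists\bar t\ V(\bar x,\bar e,\bar y,\bar t)=1\big),$$
where $U=1$ and $V=1$ are finite systems of equations and $\bar e$ is a basis of $F_2$.

Theorem A uses only Facts 1–3. Fact 6 is used only for Theorems C and D.

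## 3. A criterion for $T^f=T$

Let $\Delta$ be a group and $T=\mathrm{Th}(\Delta)$. In this section all definable sets are defined without parameters. An *existential set* is one defined by an existential formula.

Call $X\subseteq\Delta^n$ *thin* if every nonempty existential subset of $\Delta^n$ contains a nonempty existential set disjoint from $X$. Subsets and finite unions of thin sets are thin. A nonempty existential set is not thin.

The preimage of a thin set $X$ under a word map $u:\Delta^m\to\Delta^n$ is thin. Indeed, if $E$ is a nonempty existential set, so is $u(E)$. Choose a nonempty existential $E'\subseteq u(E)$ disjoint from $X$. Then $E\cap u^{-1}(E')$ is nonempty, existential, and disjoint from $u^{-1}(X)$.

**Lemma 3.1.** Suppose that no nonempty definable set is thin. Then every nonempty definable set contains a nonempty existential set.

*Proof.* Call a definable set $X$ *decided* if every nonempty existential set contains a nonempty existential set that lies in $X$ or is disjoint from $X$. A nonempty decided set contains a nonempty existential set, since otherwise it would be thin. So it suffices to show that all definable sets are decided.

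Quantifier-free sets are decided, and decided sets are closed under complements and finite intersections. Let $Y$ be decided, $\pi$ a coordinate projection, and $E$ a nonempty existential set. If $E$ misses $\pi(Y)$, there is nothing to do. Otherwise $Y\cap\pi^{-1}(E)$ is nonempty. It is decided, because existential sets are clearly decided. Hence it contains a nonempty existential set $E'$, and $\pi(E')$ is a nonempty existential subset of $E\cap\pi(Y)$. So $\pi(Y)$ is decided. ∎

The next lemma is a standard forcing argument [BR, H].

**Lemma 3.2.** Suppose that every nonempty definable set contains a nonempty existential set. Then every embedding of the generic model $M$ of $T_\forall$ into a model of $T$ is elementary. Moreover, $M\models T$ and $M$ is existentially closed.

*Proof.* For a formula $\psi(\bar c,y)$, let $O_\psi$ be the open set of groups satisfying some condition $\rho$ such that
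$$T\vdash \rho\to\neg\exists y\,\psi(\bar c,y),\qquad\text{or}\qquad T\vdash \rho\to\psi(\bar c,c_j)\ \text{ for some }j.$$
This set is dense. To see this, take a condition $\rho(\bar c,\bar d)$ for which the first alternative fails. Then $\rho(\bar x,\bar x')\wedge\psi(\bar x,y)$ defines a nonempty set. That set contains a nonempty set defined by $\exists\bar t\,\rho'(\bar x,\bar x',y,\bar t)$ with $\rho'$ quantifier-free. Substitute $\bar c,\bar d$ for $\bar x,\bar x'$ and unused constants for $y,\bar t$. The result is a condition that implies $\rho$ and satisfies the second alternative.

Let $M$ lie in all the countably many sets $O_\psi$. Every element of $M$ is a word in the $c_i$. So the Tarski–Vaught test shows that every embedding of $M$ into a model of $T$ is elementary. If $M\le M'\models T_\forall$, embed $M'$ in a model $M''$ of $T$. Then $M\prec M''$, so $M\models T$ and $M$ is existentially closed in $M'$. ∎

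## 4. Generic sets meet every nonabelian subgroup

Let $\Delta$ be a non-cyclic torsion-free hyperbolic group. A definable subset of a group is *generic* if finitely many left translates of it cover the group. We use two standard properties of stable groups [Po]:

- A definable set or its complement is generic.
- For each formula $\chi(\bar x,z)$, the statement "$\chi(\bar x,\cdot)$ is generic" is expressed by a parameter-free formula. We write this formula as $\mathsf Gz\,\chi(\bar x,z)$.

We abbreviate $\mathsf Gz_1\cdots\mathsf Gz_k$ to $\mathsf G\bar z$. Part (a) below is an instance of the usual definable-hull argument for subgroups of stable groups (see [W]). Part (b) is Poizat's argument for the genericity of a free generator.

**Lemma 4.1.**

(a) Let $M\equiv\Delta$, let $A\le M$ be any nonabelian subgroup, and let $\bar b$ be a tuple in $M$. If $M\models\mathsf G\bar z\,\chi(\bar b,\bar z)$, then $M\models\chi(\bar b,\bar a)$ for some tuple $\bar a$ in $A$.

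(b) If $\bar b$ is a tuple in $\Delta$ and $\Delta*F(\bar z)\models\chi(\bar b,\bar z)$, then $\Delta\models\mathsf G\bar z\,\chi(\bar b,\bar z)$.

*Proof.* (a) Choosing the coordinates one at a time, it suffices to show that $A$ meets every generic definable set $X\subseteq M$.

Let $S$ be the Stone space of the Boolean algebra generated by the left translates of $X$. The group $M$ acts on $S$. By stability, $S$ has finite Cantor–Bendixson rank, and $\{g:gX\in \mathfrak p\}$ is definable for each $\mathfrak p\in S$.

Let $C\subseteq S$ be the closure of the set of types of elements of $A$. Let $P$ be the finite nonempty set of points of maximal Cantor–Bendixson rank in $C$. The setwise stabilizer of $P$ is a definable subgroup containing $A$. Fact 3 gives a first-order scheme saying that proper definable subgroups are abelian. So this stabilizer is all of $M$.

Take $\mathfrak p\in P$. Since $X$ is generic, $gX\in\mathfrak p$ for some $g$. Then $X\in g^{-1}\mathfrak p$ and $g^{-1}\mathfrak p\in P\subseteq C$. Hence $X$ meets $A$.

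(b) Applying the case $k=1$ to the groups $\Delta*F(z_1,\dots,z_i)$ in turn, we reduce to $k=1$. It then suffices to show that $z$ belongs to every generic set $X$ defined over $\Delta$. By Fact 1, finitely many $\Delta$-translates of $X$ cover $\Delta*\langle z\rangle$. So $g^{-1}z\in X$ for some $g\in\Delta$. An automorphism fixing $\Delta$ sends $g^{-1}z$ to $z$, so $z\in X$. ∎

## 5. The universal core

Fix a non-cyclic torsion-free hyperbolic group $\Gamma$. This section is needed only for Theorem B.

**Lemma 5.1.** Let $H\le\Gamma$ be finitely generated and one-ended, and let $\psi:\Gamma\to H$ be a homomorphism that is injective on $H$. Then $\psi(H)=H$. Consequently $H$ is a retract of $\Gamma$, and is hyperbolic and co-Hopfian.

*Proof.* If $H$ is a closed surface group, it has negative Euler characteristic and is co-Hopfian, so $\psi(H)=H$.

Otherwise, Fact 5 gives $c\in H\setminus\{1\}$ such that the elements $\psi^n(c)$ lie in finitely many conjugacy classes of $\Gamma$. Choose $m<n$ with $\psi^m(c)$ and $\psi^n(c)$ conjugate in $\Gamma$. Applying $\psi$, we see that $d=\psi^{m+1}(c)$ and $\psi^{n-m}(d)$ are conjugate in $H$. Composing $\psi^{n-m}|_H$ with an inner automorphism of $H$ gives an injective endomorphism $\theta$ of $H$ that fixes $d\ne1$. It suffices to show that $\theta$ is onto.

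Let $R$ be a closed orientable surface group of genus two, and let $r$ generate a maximal cyclic subgroup of $R$. Since $\langle r\rangle$ is malnormal in $R$, the amalgam $\Gamma'=\Gamma*_{d=r}R$ is torsion-free hyperbolic [BF]. Its subgroups
$$K_j=\langle\theta^j(H),R\rangle=\theta^j(H)*_{d=r}R$$
are pairwise isomorphic. They are one-ended, being amalgams of one-ended groups over an infinite subgroup. By Fact 5, $gK_ig^{-1}=K_j$ for some $i<j$ and $g\in\Gamma'$.

Let $e$ be the base edge of the Bass–Serre tree of $\Gamma'$, and let $v$ be its endpoint with stabilizer $R$. The minimal subtree of $K_j$ is $K_je$. Its vertices in the $\Gamma'$-orbit of $v$ form the single orbit $K_jv$. Since $g$ maps $K_ie$ onto $K_je$, we get $gv\in K_jv$. So $g\in K_jR=K_j$, and $K_i=K_j$. Intersecting with $\Gamma$ gives $\theta^i(H)=\theta^j(H)$. As $\theta$ is injective, it is onto.

Now $(\psi|_H)^{-1}\psi$ is a retraction, so $H$ is undistorted and hence hyperbolic. The first assertion, applied with $H$ in place of $\Gamma$, shows that $H$ is co-Hopfian. ∎

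Call a finitely generated one-ended subgroup $H\le\Gamma$ *isolated* if there is a finite set $S_H\subseteq H\setminus\{1\}$ such that every homomorphism $H\to\Gamma$ killing no element of $S_H$ is injective. The same then holds for homomorphisms from $H$ to any fully residually $\Gamma$ group.

**Lemma 5.2.** For every $\Gamma$-limit group $L$ there is a finite free product $P$ of isolated groups and infinite cyclic groups such that $L$ is fully residually $P$.

*Proof.* By the chain condition in Fact 4, we may assume the lemma for all proper quotients of $L$ that are $\Gamma$-limit groups.

If $L$ is abelian, it is fully residually $\mathbb Z$. If $L$ is a nontrivial free product, apply the hypothesis to its factors and use normal forms. If $L$ is isomorphic to an isolated group, take $P=L$.

In the remaining case, for each finite $S\subseteq L\setminus\{1\}$ there is a non-injective homomorphism $L\to\Gamma$ killing no element of $S$. By Fact 4, some map $\eta_i\alpha^{-1}:L\to Q_i$ kills no element of $S$. As $S$ increases, one index $i$ occurs infinitely often. Thus $L$ is fully residually $Q_i$, and the hypothesis applies to $Q_i$. ∎

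Apply Lemma 5.2 to $L=\Gamma$. Among the isolated factors of $P$, choose $H_1,\dots,H_m$ so that none of them embeds in another and every isolated factor embeds in one of them. Put
$$\Gamma^u=H_1*\dots*H_m\quad\text{if }m\ge1,\qquad \Gamma^u=F_2\quad\text{if }m=0.$$

**Proposition 5.3.** Each $H_i$ is a retract of $\Gamma$, so $\Gamma^u$ is hyperbolic. Every homomorphism $H_i\to\Gamma^u$ killing no element of $S_{H_i}$ is an isomorphism onto a conjugate of $H_i$. Theorem B(1) holds.

*Proof.* For any group $K$, the group $K*\mathbb Z$ contains a free product of infinitely many copies of $K$. Thus $P$ embeds in $\Gamma^u*\mathbb Z$, and $\Gamma^u*\mathbb Z$ embeds in $\Gamma*\mathbb Z$. The last group is fully residually $\Gamma$ by Fact 1. So each of $\Gamma$ and $\Gamma^u*\mathbb Z$ is fully residually the other.

A homomorphism $H_i\to\Gamma^u*\mathbb Z$ killing no element of $S_{H_i}$ is therefore injective. By Kurosh's theorem its image is conjugate into some $H_j$, and $j=i$ by our choice.

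Take a homomorphism $\Gamma\to\Gamma^u*\mathbb Z$ killing no element of $S_{H_i}$, and compose it with the projection onto $H_i$. By the previous paragraph the result is injective on $H_i$. Lemma 5.1 now gives the first two assertions. Fact 1 gives $\Gamma^u\equiv\Gamma^u*\mathbb Z$, so $\Gamma$ and $\Gamma^u$ have the same universal theory.

Suppose that $\Gamma_1$ and $\Gamma_2$ have the same universal theory. Then any two of the finitely presented groups $\Gamma_1,\Gamma_2,\Gamma_1^u,\Gamma_2^u$ are fully residually each other. Hence each one-ended factor of either core embeds in a one-ended factor of the other. For a factor $H_i$ of $\Gamma_1^u$ we obtain embeddings $H_i\to H'_j\to H_k$, where $H'_j$ is a factor of $\Gamma_2^u$. Then $k=i$, and the co-Hopf property gives $H'_j\cong H_i$. By symmetry the two cores have the same factors.

This also shows that the core does not depend on the choices made. The converse implication in B(1) is clear. ∎

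For example, every nonabelian hyperbolic limit group has core $F_2$. If $\Gamma$ is one-ended and $\mathrm{Out}(\Gamma)$ is finite, then $\Gamma$ is isolated by Fact 4, so $\Gamma^u=\Gamma$.

## 6. Proofs of Theorems A and B

Let $\Delta=\Gamma^u$. For Theorem A, take $\Delta=F_2$. We first find a generating tuple $\bar h$ of $\Delta$, a quantifier-free formula $E(\bar x)$, and a tuple of words $\tau(\bar x,\bar z)$ such that:

(i) $\Delta\models E(\bar h)$, and every solution of $E$ in $\Delta$ has two noncommuting coordinates;

(ii) for every solution $\bar b$ of $E$ in $\Delta$, some automorphism of $\Delta*F(\bar z)$ sends $\bar h$ to $\tau(\bar b,\bar z)$.

If $\Delta=F_2$, let $\bar h$ be a basis, let $E$ be $[x_1,x_2]\ne1$, and let $\tau=(z_1,z_2)$.

If $\Delta=H_1*\dots*H_m$, let $\bar h=(\bar h_1,\dots,\bar h_m)$, where $\bar h_i$ generates $H_i$. Let $E$ say that each assignment $\bar h_i\mapsto\bar x_i$ defines a homomorphism killing no element of $S_{H_i}$. This is a formula because $H_i$ is finitely presented. Put
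$$\tau(\bar x,\bar z)=(z_1\bar x_1z_1^{-1},\dots,z_m\bar x_mz_m^{-1}).$$
By Proposition 5.3, a solution of $E$ has the form $\bar b_i=g_i\alpha_i(\bar h_i)g_i^{-1}$ with $g_i\in\Delta$ and $\alpha_i\in\mathrm{Aut}(H_i)$. The elements $z_ig_i$ form a basis of a free complement of $\Delta$. So applying $\alpha_i$ to $H_i$ and then conjugating $H_i$ by $z_ig_i$ defines the automorphism required in (ii).

**Claim.** No nonempty $\emptyset$-definable set $X\subseteq\Delta^n$ is thin.

Write an element of $X$ as $u(\bar h)$, where $u$ is a word map. By (ii) and Fact 1, for every solution $\bar b$ of $E$ in $\Delta$ the formula $u(\tau(\bar b,\bar z))\in X$ holds in $\Delta*F(\bar z)$. By Lemma 4.1(b),
$$\Delta\models\forall\bar x\,\big(E(\bar x)\to\mathsf G\bar z\ \ u(\tau(\bar x,\bar z))\in X\big).$$

Now let $\bar b$ satisfy $E$ in an arbitrary model of $\mathrm{Th}(\Delta)$. The subgroup $\langle\bar b\rangle$ is nonabelian by (i). So Lemma 4.1(a) gives a tuple of words $\bar w$ with $u(\tau(\bar b,\bar w(\bar b)))\in X$.

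By compactness, finitely many tuples $\bar w$ suffice. That is, there are word maps $t_1,\dots,t_r$ with
$$E(\Delta)\subseteq t_1^{-1}(X)\cup\dots\cup t_r^{-1}(X).$$
If $X$ were thin, the nonempty existential set $E(\Delta)$ would be thin, which is impossible. This proves the claim.

Lemma 3.1 now gives B(2). Lemma 3.2 gives A(2) and, together with B(1), gives B(3).

For A(1), choose a nonempty existential set contained in $\varphi(F_2)$, and a point $\bar u(e_1,e_2)$ in it. Any noncommuting $p,q\in F_2$ define an embedding $F_2\to F_2$ by $e_1\mapsto p$, $e_2\mapsto q$. Embeddings preserve existential formulas, so $F_2\models\varphi(\bar u(p,q))$. ∎

**Corollary 6.1** ([KS1, KS2]). $\mathrm{Th}(\Gamma)$ has no model companion.

*Proof.* A model companion would equal $\mathrm{Th}(\Gamma)^f=\mathrm{Th}(\Gamma^u)$. This theory is not model complete, because $\Gamma^u*\langle z^2\rangle\le\Gamma^u*\langle z\rangle$ is not elementary. ∎

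**Corollary 6.2.** Every $\exists\forall\exists$ sentence in $T_{fg}$ holds in every nonabelian locally free group and in every existentially closed model of $(T_{fg})_\forall$.

*Proof.* By Theorem A(1), in nonabelian groups the sentence follows from a $\forall\exists$ sentence in $T_{fg}$. Such sentences pass to directed unions and to existentially closed subgroups. ∎

For locally free groups this is sharp. The $\forall\exists\forall$ sentence "every element commutes with a nonsquare" fails in $\mathbb Q*\mathbb Z$.

**Corollary 6.3.** The generic model of $(T_{fg})_\forall$ is a perfect ascending union of free groups of rank two. There are $2^{\aleph_0}$ countable existentially closed, elementarily free groups, none of which embeds in another.

*Proof.* In a model of $(T_{fg})_\forall$, any two noncommuting elements freely generate a free group. Consider the groups in which $c_1,\dots,c_n$ lie in the derived subgroup of $\langle c_j,c_k\rangle$ for some noncommuting $c_j,c_k$. They form an open set. This set is dense: realize a given condition in $F_2$, embed $F_2$ in its own derived subgroup, and name a basis by unused constants. This proves the first assertion.

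Let $M$ be perfect and $1\ne a\in M$. For each $n$, the element $a$ satisfies an existential formula $\varepsilon_n(x)$ implying that $x$ is a nontrivial element of the $n$-th derived subgroup. No element of $F_2$ satisfies all the $\varepsilon_n$. So by Theorem A(1), given a word $t$ in the constants, every condition can be strengthened to one that implies some $\neg\varepsilon_n(t)$. Hence the groups containing a copy of $M$ form a meager set.

Embeddability is an analytic relation, so it is meager by the Kuratowski–Ulam theorem. Mycielski's theorem gives the required family. ∎

## 7. Proof of Theorem C

The following lemma is a variant of Merzlyakov's method of replacing marked subwords by variables. Let $H'$ be a copy of a subgroup $H\le F$, and write $h'\in H'$ for the copy of $h\in H$. Let $\pi:H'*F\to F$ send $h'$ to $h$ and fix $F$.

**Lemma 7.1.** Let $U(\bar x,\bar y)=1$ be a finite coefficient-free system of total length $n$. Let $H\le F$ be a $(30n+7)$-small cancellation subgroup. If $U(\bar h,\bar g)=1$ with $\bar h$ in $H$ and $\bar g$ in $F$, then there is a tuple $\tilde g$ in $H'*F$ with $\pi(\tilde g)=\bar g$ and $U(\bar h',\tilde g)=1$.

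*Proof.* Let $w_1,\dots,w_k$ and $\lambda$ be as in the definition, and put $r=\lambda+1$. A word of length at least $r$ occurs at most once in the list $w_1^{\pm1},\dots,w_k^{\pm1}$. Since $2r+1\le5\lambda$, each $w_i$ contains disjoint subwords $v_{i,1},\dots,v_{i,6n+1}$ of length $2r+1$ that avoid its first and last $\lambda$ letters.

For each $t$, define a map of sets $s_t:F\to F*F(z_1,\dots,z_k)$ as follows. In a reduced word, replace the middle letter of each occurrence of $v_{i,t}^{\pm1}$ by $z_i^{\pm1}$. The words $v_{i,t}^{\pm1}$ are distinct and have equal length, so this is well defined. We have $s_t(1)=1$ and $s_t(g^{-1})=s_t(g)^{-1}$.

The word $s_t(w_i)$ contains exactly one new letter, namely $z_i$. So we may identify $F*F(\bar z)$ with $H'*F$ by putting $w_i'=s_t(w_i)$. Under this identification $\pi$ sends $z_i$ to the middle letter of $v_{i,t}$. Thus $\pi s_t=\mathrm{id}_F$.

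*Step 1: $s_t(h)=h'$ for all $h\in H$.* The reduced form of $h$ is a concatenation of blocks. Each block is some $w_i^{\pm1}$ with at most $\lambda$ letters removed from each end, so it contains its designated copy of $v_{i,t}^{\pm1}$. Any occurrence of some $v_{j,t}^{\pm1}$ meets at most two blocks, so at least $r$ consecutive letters of it lie in one block. By uniqueness of occurrences, it is the designated copy in that block. Hence $s_t(h)=h'$.

*Step 2: choice of $t$.* Evaluating $U(\bar h,\bar g)$ from left to right involves at most $n$ products $g_1g_2$. For each of them write
$$g_1=\alpha\cdot\beta,\qquad g_2=\beta^{-1}\cdot\gamma,\qquad g_1g_2=\alpha\cdot\gamma,$$
all reduced as written. This specifies at most $3n$ cut points in reduced words.

Suppose an occurrence of $v_{i,t}^{\pm1}$ crosses a cut point. Then it contains the $r$ letters immediately to the left of the cut, or the $r$ letters immediately to the right. Each of these two words is a subword of at most one of the words $v_{i,t}^{\pm1}$. So each cut point is crossed for at most two values of $t$. Choose $t\le6n+1$ for which no cut point is crossed.

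For this $t$, each of our products satisfies
$$s_t(g_1)s_t(g_2)=s_t(\alpha)s_t(\beta)s_t(\beta)^{-1}s_t(\gamma)=s_t(g_1g_2).$$
Hence $U(s_t(\bar h),s_t(\bar g))=1$. By Step 1, $\tilde g=s_t(\bar g)$ is as required. ∎

*Proof of Theorem C.* First consider a coefficient-free formula
$$\sigma(\bar x)=\exists\bar y\,\big(U(\bar x,\bar y)=1\wedge\neg\exists\bar t\ V(\bar x,\bar y,\bar t)=1\big).$$
Take $N$ so large that Lemma 7.1 applies to both $U$ and $V$.

Suppose $H\models\sigma(\bar h)$, with witness $\bar g$ in $H$. If $V(\bar h,\bar g,\bar t)=1$ had a solution in $F$, the lemma would lift it to $H'*F$. Retracting onto $H'$ would then give a solution in $H$. So $F\models\sigma(\bar h)$.

Conversely, suppose $F\models\sigma(\bar h)$, with witness $\bar g$. Lift $\bar g$ to $\tilde g$ by the lemma. A solution of $V(\bar h',\tilde g,\bar t)=1$ in $H'*F$ would map under $\pi$ to a solution of $V(\bar h,\bar g,\bar t)=1$ in $F$. So $H'*F\models\sigma(\bar h')$. By Fact 1, $H'\prec H'*F$, and therefore $H\models\sigma(\bar h)$.

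The theorem thus holds for Boolean combinations of such formulas. For an arbitrary $\varphi(\bar x)$, Fact 6 gives such a combination $\beta(\bar x,\bar v)$ for which a basis of $F_2$ satisfies
$$\gamma(\bar v):=\forall\bar x\,\big(\varphi(\bar x)\leftrightarrow\beta(\bar x,\bar v)\big).$$
Apply Theorem A(1) to $\gamma$ to obtain words $\bar u$. The tuple $\bar d=\bar u(w_1,w_2)$ lies in $H$ and satisfies $\gamma$ both in $H$ and in $F$. With $N$ chosen for $\beta$,
$$H\models\varphi(\bar h)\iff H\models\beta(\bar h,\bar d)\iff F\models\beta(\bar h,\bar d)\iff F\models\varphi(\bar h).\qquad∎$$

**Corollary 7.2.** Let $K_1\le K_2\le\cdots$ be finitely generated free groups such that $K_n$ is an $N_n$-small cancellation subgroup of $K_{n+1}$, with $N_n\to\infty$. Then $\bigcup_nK_n$ is elementarily free.

*Proof.* Given a sentence, all but finitely many of the inclusions preserve the truth values of all its subformulas. The usual induction for elementary chains applies. ∎

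## 8. Proof of Theorem D

The next lemma uses the long-power construction of [CGN], also used in [KS1, KS2]. Here we need a single pair of words that works for every noncommuting pair.

**Lemma 8.1.** Let $n\ge20$, and let $p,q$ be noncommuting elements of a finitely generated free group $F$. Then $U_n(p,q)$ and $V_n(p,q)$ freely generate an $\lfloor n/5\rfloor$-small cancellation subgroup of $F$.

*Proof.* We work in the Cayley tree. The action is free, which gives:

(∗) If $g$ and $h$ have the same translation length $\ell>0$ and their axes share a segment of length $\ell$, then $h=g^{\pm1}$.

*Normalization.* The elements $p$ and $p_1=qp^{-1}q^{-1}$ do not commute, and they have the same translation length $\ell$. By (∗), their axes share less than $\ell$. The standard description of a product of two hyperbolic isometries [Ch, Chapter 3] shows that $a=p^2p_1^2=[p^2,q]$ has translation length $L\ge2\ell$, and that its axis $A$ meets the axis of $p$.

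The conclusion of the lemma is invariant under conjugation. So we may assume that $a$ and $p$ are cyclically reduced, with $|p|\le|a|=L$. Since $p$ does not commute with $a$, we have $p^{\pm1}A\ne A$. By (∗), distinct translates of $A$ share less than $L$.

*Reduced forms.* In a product $a^jp^{\pm1}a^k$ with $j,k\ge20$, at most $2L$ letters cancel from each power of $a$. Indeed, at most $L$ letters cancel against $p^{\pm1}$, and any further cancellation traces a common segment of $A$ and $p^{\pm1}A$.

So the geodesics $[1,U_n(p,q)]$ and $[1,V_n(p,q)]$ are concatenations of blocks $R_is_i$, indexed by $1\le i\le2n$ and by $2n<i\le4n$ respectively. Here $R_i$ lies on a translate $A_i$ of $A$, consecutive translates along each geodesic are distinct, and
$$(ni-4)L\le|R_i|\le niL,\qquad |s_i|\le L.$$

A *run* of one of these geodesics is its intersection with a translate of $A$, provided the intersection has length at least $3L$. A run shares at least $L$ with some $R_i$. So the runs are exactly the intersections $\widehat R_i$ of the geodesic with its lines $A_i$. The run $\widehat R_i$ extends $R_i$ by less than $2L$ at each end, so its length differs from $niL$ by at most $4L$. Since $n>8$, all $4n$ runs have different lengths.

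*Pieces.* A piece gives geodesics $P,P'$ among our two, a segment $I\subseteq P$, and $g\in F$ with $gI\subseteq P'$, where $g\ne1$ or $P\ne P'$.

Suppose $|I|\ge(8n^2+7)L$. Each block has length at most $(4n^2+1)L$. So $I$ contains a block at distance more than $2L$ from its ends, and hence contains a run $\widehat R_i$ in its interior. Then $g\widehat R_i$ is a run of $P'$ of the same length. Therefore $P'=P$ and $g\widehat R_i=\widehat R_i$. So $g^2$ fixes a vertex and $g=1$, a contradiction.

All pieces thus have length at most $\lambda=9n^2L$. Both words have length at least
$$\sum_{i=1}^{2n}(ni-4)L\ \ge\ 2n^3L\ \ge\ \frac n5\,\lambda.\qquad∎$$

*Proof of Theorem D.* By Lemma 8.1, $G$ is the ascending union of the rank two free groups $G_n=\langle x_n,y_n\rangle$. The word problem is solved by rewriting a word in a single $G_n$. The words $U_n,V_n$ lie in the derived subgroup of $F(p,q)$, so $G$ is perfect.

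Let $f:G\to M$ be a nontrivial homomorphism, with $M\models T_{fg}$. Its image is perfect, hence nonabelian. So for all large $n$ the elements $f(x_n),f(y_n)$ do not commute, and therefore freely generate a free group. Thus $f$ is injective.

Fix a formula $\varphi$, and let $n$ be so large that Theorem C holds for $\varphi$ with $N=\lfloor n/5\rfloor$. Let $\bar h=\bar t(x_n,y_n)$ be a tuple with $G_n\models\varphi(\bar h)$. By Lemma 8.1 and Theorem C, the sentence
$$\forall p,q\ \Big([p,q]\ne1\to\varphi\big(\bar t(U_n(p,q),V_n(p,q))\big)\Big)$$
holds in $F_2$, and hence in $M$. Taking $(p,q)=(f(x_{n+1}),f(y_{n+1}))$ gives $M\models\varphi(f(\bar h))$. The same applies to $\neg\varphi$. So for all large $n$ and all $\bar h$ in $G_n$,
$$G_n\models\varphi(\bar h)\iff M\models\varphi(f(\bar h)).\tag{1}$$

Now suppose $M\models\exists y\,\psi(f(\bar h),y)$ with $\bar h$ in $G$. Choose $n$ such that $\bar h$ lies in $G_n$ and (1) holds for both $\psi$ and $\exists y\,\psi$. Then there is $b\in G_n$ with $G_n\models\psi(\bar h,b)$, and so $M\models\psi(f(\bar h),f(b))$. By the Tarski–Vaught test, $f$ is elementary.

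Since $G$ is locally free, it satisfies $(T_{fg})_\forall$. Any model of $(T_{fg})_\forall$ containing $G$ embeds in a model of $T_{fg}$, in which $G$ is elementary. So $G$ is elementarily free and existentially closed. ∎

## 9. An open question

Theorem A(2) concerns a comeager set of existentially closed models. For arbitrary ones we have proved only Corollary 6.2. We do not know whether every existentially closed model of the universal theory of free groups is elementarily free.
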